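\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\fX}{\mathfrak{X}}
\newcommand{\OT}{\mathrm{OT}}
\newcommand{\OTX}{\mathrm{OT}_{\mathfrak{X}}}
\newcommand{\WO}{\mathrm{WO}}
\newcommand{\GMT}{\mathbf{GMT}}
\newcommand{\LPM}{\mathbf{LPM}}
\newcommand{\RCA}{\mathbf{RCA}_0}
\newcommand{\ACA}{\mathbf{ACA}_0}
\newcommand{\PCA}{\Pi^1_1\mbox{-}\mathbf{CA}}
\newcommand{\BI}{\mathbf{BI}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\lev}{\mathrm{lev}}
\newcommand{\In}{\mathrm{In}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Oo}{\Omega_{\omega}}

\begin{document}
\title{Well-ordering principles and the graph minor theorem}
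\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the graph minor theorem implies the well-foundedness of $\psi_0(\Oo^2)$, which raises the lower bound $\psi_0(\Oo)$ of Friedman, Robertson and Seymour. Hence the theorem is strictly stronger than its restriction to bounded tree-width, and it is unprovable from $\Pi^1_1$ comprehension with full induction, even for graphs without a $K_8$ minor.
\\[1ex]
MSC 03B30 03F15 03F35 05C83
\end{abstract}

\section{Introduction}
Our subject is the strength of the $\Pi^1_1$ statement
\[
\GMT:\qquad \text{for all finite graphs $H_0,H_1,\ldots$ there are $i<j$ with $H_i\preceq H_j$},
\]
where $\preceq$ is the minor relation. This is the graph minor theorem of Robertson and Seymour \cite{GM20}. We write $\WO(\fX)$ if the linear ordering $\fX$ has no infinite descending sequence. Ordinals are expressed by Buchholz' functions $\psi_v$ and identified with their notations (see Section \ref{s2}). For the subsystems of second order arithmetic we refer to \cite{SOSA}. The absence of the subscript $0$ indicates induction for all formulas.

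The known lower bound dates from 1987. It rests on Friedman's extension of Kruskal's theorem by a gap condition \cite{Si85}.

\begin{theorem}[Friedman, Robertson, Seymour \cite{FRS}]\label{frs}
$\ACA$ proves the equivalence of these statements:
\begin{itemize}
\item[(i)] $\GMT$ for sequences of bounded tree-width.
\item[(ii)] The extended Kruskal theorem.
\item[(iii)] $\WO(\psi_0(\Oo))$.
\end{itemize}
\end{theorem}

An upper bound was extracted from the Graph Minors series much later.

\begin{theorem}[Krombholz, Rathjen \cite{KR}]\label{kr}
$\GMT$ is provable in $\PCA_0$ together with $\Pi^1_2$ bar induction and $\Pi^1_3$ induction, and hence in $\PCA+\BI$.
\end{theorem}

Classical ordinal analysis supplies a scale for these results. Each theory below proves $\WO(\alpha)$ for every notation $\alpha$ less than its ordinal and for no other notation.

\begin{theorem}[see \cite{BFPS,Po}]\label{scale}
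The theories $\PCA_0$, $\PCA$ and $\PCA+\BI$ have the proof-theoretic ordinals $\psi_0(\Oo)$, $\psi_0(\Oo\cdot\varepsilon_0)$ and $\psi_0(\varepsilon_{\Oo+1})$, respectively.
\end{theorem}

This leaves a basic question. Is $\GMT$ any stronger than its bounded tree-width case, and in particular, does it go beyond $\PCA$? The problem of raising the lower bounds for the theorems of the Graph Minors series is discussed in \cite{KR}. As far as we know, Theorem \ref{frs} has remained the best lower bound for $\GMT$. We shall answer both parts of the question affirmatively.

The idea comes from the study of well-ordering principles. Rathjen and Valencia Vizca\'ino relativize the Howard--Bachmann ordinal to an arbitrary ordering $\fX$. They insert $\fX$ \emph{above} the cardinal that is collapsed, which makes the resulting ordering $\vartheta_{\fX}$ strong enough for the following.

\begin{theorem}[Rathjen, Valencia Vizca\'ino \cite{RV}]
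In $\RCA$, the principle $\forall\fX\,[\WO(\fX)\to\WO(\vartheta_{\fX})]$ holds if and only if each set belongs to a countable coded $\omega$-model of bar induction.
\end{theorem}

Thomson and Rathjen \cite{TR} treat $\omega$-models of $\Pi^1_1$ comprehension in the same way, with the elements $x$ of $\fX$ entering as multiples $\Oo\cdot x$. A recent theorem of this type is in \cite{FKM}.

It is this relativization that we use. We define a system $\OTX$ of notations $\psi_k(\Oo\cdot x+\beta)$ and realize it, for every linear ordering $\fX$, by planar graphs with labels in $\fX$. Since $\fX$ is arbitrary, we may then take for $\fX$ a part of the unrelativized notation system, and replace each label by the graph which represents it.

Let $\GMT_t$ be $\GMT$ for graphs without a $K_t$ minor. Let $\LPM$ state that, for every well-ordering $\mathfrak Y$, the finite planar graphs with vertex labels in $\mathfrak Y$ are well-quasi-ordered by the labelled minor relation. This is a special case of the labelled graph minor theorem \cite{GM20,GM23}.

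\begin{theorem}[Main Theorem]\label{main}
The following are provable in $\RCA$.
\begin{itemize}
\item[(i)] $\LPM$ implies $\forall\fX\,[\WO(\fX)\to\WO(\OTX)]$.
\item[(ii)] For all natural numbers $\nu\geq1$, $\GMT_{\nu+7}$ implies $\WO(\psi_0(\Oo\cdot\Omega_\nu))$.
\item[(iii)] $\GMT$ implies $\WO(\psi_0(\Oo^2))$.
\end{itemize}
\end{theorem}

\begin{corollary}
$\PCA$ does not prove $\GMT_8$. Even over $\PCA$, the graph minor theorem follows neither from its bounded tree-width case nor from the extended Kruskal theorem.
\end{corollary}
\begin{proof}
We have $\psi_0(\Oo)<\psi_0(\Oo\cdot\varepsilon_0)<\psi_0(\Oo\cdot\Omega_1)$. By Theorem \ref{scale}, $\PCA$ proves the statements in Theorem \ref{frs} but does not prove $\WO(\psi_0(\Oo\cdot\Omega_1))$. Now use Theorem \ref{main}(ii) with $\nu=1$.
\end{proof}

We do not determine the exact strength of $\GMT$; see Remark \ref{last}.

\subsection{Plan of the paper}
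Subsection \ref{s1} collects two standard facts about minors. Section \ref{s2} defines $\OTX$. In Section \ref{s3} each notation is turned into a triangulation of the sphere, its landscape. Section \ref{s4} shows that a minor relation between landscapes forces an inequality between notations, which gives part (i) of the Main Theorem. In Section \ref{s5} the labels are replaced by further landscapes, and parts (ii) and (iii) follow. The formalization in $\RCA$ is addressed at the end.

\subsection{Minors}\label{s1}
Graphs are finite and simple. A \emph{model} of $H$ in $H'$ is a family $(M_x)_{x\in V(H)}$ of disjoint, nonempty, connected subsets of $V(H')$ such that $H'$ has an edge between $M_x$ and $M_y$ whenever $xy$ is an edge of $H$. We have $H\preceq H'$ if there is a model. For the labelled minor relation, each $M_x$ must also contain a vertex whose label is at least that of $x$.

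\begin{lemma}\label{contraction}
Let $H$ and $H'$ be triangulations of the sphere, and let $(M_x)$ be a model of $H$ in $H'$. There is a surjection $\pi:V(H')\to V(H)$ with $M_x\subseteq\pi^{-1}(x)$ such that
\begin{itemize}
\item[(i)] preimages of connected sets are connected,
\item[(ii)] adjacent vertices have equal or adjacent images.
\end{itemize}
\end{lemma}
\begin{proof}
As $H'$ is connected, we can enlarge the sets $M_x$ one vertex at a time until they partition $V(H')$ into connected sets. This defines $\pi$, and (i) is clear. Contracting the parts yields a planar graph with $H$ as a spanning subgraph. Since $H$ is maximal planar, the two coincide. This is (ii).
\end{proof}

An \emph{adhesion set} of a tree-decomposition is the intersection of two adjacent bags. A connected set that meets two bags meets every adhesion set on the path between them.

\begin{lemma}\label{bag}
Suppose that $H'$ has a tree-decomposition whose adhesion sets are cliques with at most $r$ vertices. If $H$ is $(r+1)$-connected and $(M_x)$ is a model of $H$ in $H'$, then $(M_x\cap T)$ is a model of $H$ for some bag $T$.
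\end{lemma}
\begin{proof}
At most $r$ of the sets $M_x$ meet a given adhesion set. The others have a nonempty connected union, so they all lie on one side of it. Direct the corresponding edge of the tree towards that side. Some bag $T$ has no outgoing edge. Every $M_x$ meets $T$, since otherwise it would lie strictly beyond an edge at $T$, and this edge would be outgoing.

A path that leaves $T$ and returns does so through a single adhesion set, which is a clique. Hence every connected set has a connected intersection with $T$. Apply this to each $M_x$, and to $M_x\cup M_y$ for each edge $xy$ of $H$.
\end{proof}

\section{Relativizing Buchholz' notation system}\label{s2}
We first recall the system of \cite[Section 2]{Bu}.

\begin{definition}
A \emph{term} is a finite formal sum of \emph{principal terms} $D_va$, where $v\leq\omega$ and $a$ is a term. The empty sum is $0$. Principal terms $D_va$ are compared lexicographically by $(v,a)$. Sums are compared lexicographically, a proper initial segment being smaller. Put
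\[
G_u(D_va)=\begin{cases}\{a\}\cup G_u(a)&\text{if }u\leq v,\\ \emptyset&\text{otherwise,}\end{cases}
\]
and let $G_u$ of a sum be the union over its summands. The set $\OT$ consists of the terms in which all sums are weakly decreasing and every subterm $D_va$ satisfies $c<a$ for all $c\in G_v(a)$.
\end{definition}

By \cite{Bu}, reading $D_v$ as $\psi_v$ embeds $\OT$ into the ordinals, and the value of a term $a<D_10$ in $\OT$ is the order type of its predecessors. Moreover $\psi_v(0)=\Omega_v$ for $v>0$, and $\psi_\omega(\xi)=\Oo\cdot\omega^\xi$ for $\xi<\varepsilon_{\Oo+1}$. Accordingly, $\WO(\psi_0(\Oo\cdot\Omega_\nu))$ and $\WO(\psi_0(\Oo^2))$ refer to the segments of $\OT$ below
\[
D_0D_\omega D_\nu0\qquad\text{and}\qquad D_0D_\omega D_\omega0 .
\]
Note that a nonempty weakly decreasing sum is at least as large as each summand, and that it becomes smaller when its first summand is deleted.

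Now fix a linear ordering $\fX$. It need not be well-founded. The expression $\sD_k(x,\beta)$ below is meant to suggest $\psi_k(\Oo\cdot x+\beta)$, but only its formal properties will matter.

\begin{definition}
An \emph{$\fX$-term} is a finite formal sum of principal $\fX$-terms $p=\sD_k(x,\beta)$. Here $k<\omega$ is the \emph{level} of $p$, $x\in\fX$ is its \emph{label}, and the $\fX$-term $\beta$ is its \emph{body}. Principal terms are compared lexicographically by $(k,x,\beta)$. Sums and pairs $(x,\beta)$ are also compared lexicographically. Put
\[
E_k(\sD_j(x,\beta))=\begin{cases}\{(x,\beta)\}\cup E_k(\beta)&\text{if }k\leq j,\\ \emptyset&\text{otherwise,}\end{cases}
\]
and take unions for sums. The linear ordering $\OTX$ consists of the $\fX$-terms in which all sums are weakly decreasing and every subterm $\sD_k(x,\beta)$ satisfies
\begin{equation}\label{nf}
(y,\gamma)<(x,\beta)\quad\text{for all }(y,\gamma)\in E_k(\beta).
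\end{equation}
Let $\lev(\beta)$ be the level of the first summand of $\beta$, with $\lev(0)=0$. For $p=\sD_k(x,\beta)$ put
\[
\eta(p)=\bigl(\max(k,\lev(\beta))+2\bigr)^2-k .
\]
\end{definition}

Observe that $\eta(p)\geq 2j+4$ whenever $j\leq\max(k,\lev(\beta))$.

\begin{lemma}\label{rank}
Let $q_i=\sD_{k_i}(x_i,\beta_i)$ be elements of $\OTX$, and compare the pairs $(x_i,\eta(q_i))$ lexicographically.
\begin{itemize}
\item[(i)] If $k_0=k_1$ and $(x_0,\eta(q_0))<(x_1,\eta(q_1))$, then $q_0<q_1$.
\item[(ii)] Let $m\geq1$. Suppose that $q_{i+1}$ is a summand of $\beta_i$ and $k_{i+1}>k_0$ for all $i<m$. Then $(x_m,\eta(q_m))<(x_0,\eta(q_0))$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) This is clear if $x_0<x_1$. Otherwise $x_0=x_1$ and $\eta(q_0)<\eta(q_1)$. Then $\lev(\beta_0)<\lev(\beta_1)$, so $\beta_0<\beta_1$.

(ii) By (\ref{nf}) we have $(x_i,\beta_i)\leq(x_0,\beta_0)$ for all $i\leq m$. So we may assume $x_m=x_0$. Put $n=\lev(\beta_0)$. Then $n\geq k_1>k_0$, and
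\begin{equation}\label{eq2}
x_i=x_0\quad\Longrightarrow\quad\lev(\beta_i)\leq n .
\end{equation}
We claim that $k_m\leq n$. If not, let $i<m$ be maximal with $k_i\leq n$. Then $(x_m,\beta_m)\in E_{k_i}(\beta_i)$, so (\ref{nf}) gives $x_i\geq x_m$, that is, $x_i=x_0$. By (\ref{eq2}) we get $k_{i+1}\leq n$, contrary to the choice of $i$ or to the assumption on $k_m$. Hence $\max(k_m,\lev(\beta_m))\leq n$, and
\[
\eta(q_m)\leq(n+2)^2-k_m<(n+2)^2-k_0=\eta(q_0).\qedhere
\]
\end{proof}

\section{Landscapes}\label{s3}
The notations below a given element of $\OTX$ may involve arbitrarily large levels. We therefore represent them by graphs of unbounded tree-width. The picture is a mountain range, in which height is the distance from a vertex $z$. Each principal subterm is a mountain that carries its label on the peak. It is joined to its parent by a pass whose height records its level.

Fix an integer $N\geq2$ and let $\beta\in\OTX$. The \emph{proper occurrences} of $\beta$ are the occurrences of principal subterms. We add one further occurrence, the \emph{root} $\rho$, with body $\beta$ and $\eta(\rho)=(\lev(\beta)+2)^2$. The \emph{children} of an occurrence are the summands of its body. Inequalities between occurrences refer to the underlying terms.

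\begin{definition}
The tree $S=S(\beta)$ and its height function $h$ are given as follows.
\begin{enumerate}
\item For each occurrence $p$ there is a path, the \emph{spine} of $p$, whose vertices have the heights $N+1,N+2,\ldots,N+\eta(p)$ in this order. Its highest vertex is the \emph{peak} $c_p$. We write $o$ for $c_\rho$.
\item For each proper occurrence $p$, of level $k$ say, there is a vertex $g_p$ of height $N+2k$, called a \emph{gate} of level $k$. Its two neighbours are the vertices of height $N+2k+1$ on the spines of $p$ and of the parent of $p$.
\end{enumerate}
For proper $p$, let $S_p$ be the component of $S-g_p$ that contains $c_p$. Put $S_\rho=S$.
\end{definition}

Heights of adjacent vertices of $S$ differ by exactly one. The gates are the only vertices with two higher neighbours.

\begin{definition}
The \emph{landscape} $\Delta(\beta)$ is constructed in three steps. Draw $S$ on the sphere according to some fixed rule. Let $v_0,\ldots,v_{m-1}$ be the closed walk around its single face, with indices modulo $m$. Here $m$ is twice the number of edges of $S$, so $m\geq6$.
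\begin{enumerate}
\item Put a vertex $z$ into the face. For each $i$ draw a path
\[
z=r_{i,0},\ r_{i,1},\ \ldots,\ r_{i,h(v_i)}=v_i
\]
with new inner vertices, which reaches $v_i$ in the $i$th corner of the walk. We call it a \emph{rib} of $v_i$. The ribs $i$ and $i+1$ and the edge $v_iv_{i+1}$ bound the $i$th \emph{strip}.
\item Let $\mu_i=\min(h(v_i),h(v_{i+1}))$. In the $i$th strip draw the \emph{rungs} $r_{i,d}r_{i+1,d}$ for $1\leq d<\mu_i$. They cut the strip into $\mu_i$ faces: a triangle at $z$, then quadrangles, and finally a pentagon.
\item Put a vertex $f_{i,d}$ into the $d$th of these faces, for $1\leq d\leq\mu_i$, and join it to all vertices of that face.
\end{enumerate}
Extend $h$ by $h(r_{i,d})=h(f_{i,d})=d$. Each vertex $x\neq z$ has a \emph{base} $b(x)\in S$. Namely, $b(r_{i,d})=v_i$, and $b(f_{i,d})$ is the higher one of $v_i$ and $v_{i+1}$.
\end{definition}

\begin{lemma}\label{land}
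\begin{itemize}
\item[(i)] $\Delta(\beta)$ is a triangulation of the sphere, and $h(x)$ is the distance from $x$ to $z$.
\item[(ii)] If $Y$ is connected and $z\notin Y$, then $b(Y)$ is connected in $S$.
\item[(iii)] Let $v\in S$ have $e$ higher and $e'$ lower neighbours in $S$. Then $b^{-1}(v)$ consists of $v$ and of $e+3e'$ vertices of each height $1,\ldots,h(v)-1$. Every $x\in b^{-1}(v)$ is joined to $v$ by a path in $b^{-1}(v)$ whose heights are at least $h(x)$.
\item[(iv)] The shortest paths from a gate $g$ to $z$ are exactly its two ribs. Their union is $b^{-1}(g)\cup\{z\}$.
\item[(v)] $\Delta(\beta)$ has $\lfloor(N-1)/2\rfloor$ disjoint subgraphs that each have a $K_4$ minor.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Rungs join inner vertices of ribs, and $m>2$. So after step 2 the graph is simple and every face is bounded by a cycle. Step 3 makes it a simple triangulation. Heights of adjacent vertices differ by at most one, and each $x\neq z$ has a lower neighbour.

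(ii) Every edge lies in some strip. The vertices of the $i$th strip other than $z$ have base $v_i$ or $v_{i+1}$.

(iii) The vertex $v$ has $e+e'$ ribs, and it is the higher end in $2e'$ strips. Each of these strips has $\mu_i=h(v)-1$. From $f_{i,d}$ one can step to the vertex of height $d$ on the rib of $v$, and then ascend that rib.

(iv) A gate is the lower end in all its strips, so no $f_{i,d}$ has base $g$. For a vertex on a rib of $g$, all lower neighbours lie on the ribs of $g$, directly beneath it. By (i), a shortest path to $z$ descends at each step.

(v) For $1\leq d<N$ the rungs of height $d$ form a cycle. Take two consecutive such cycles with the rib edges between them. Contracting one cycle gives a wheel.
\end{proof}

For any occurrence $p$ put $\In(p)=b^{-1}(S_p)$. For proper $p$, let $\Out(p)$ be the preimage under $b$ of the other component of $S-g_p$. Both sets are connected by Lemma \ref{land}(iii).

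\section{Proof of the Main Theorem: The planar part}\label{s4}
This section establishes the following result. Both landscapes are formed with the same $N$. We write $S',z',o'$ for the objects that belong to $\beta'$, and use $h$ and $b$ in both graphs.

\begin{proposition}\label{planar}
Let $\beta,\beta'\in\OTX$, and let $(M_x)$ be a model of $\Delta(\beta)$ in $\Delta(\beta')$. Assume that
\begin{itemize}
\item[(a)] $z'\in M_z$ and $o'\in M_o$,
\item[(b)] for every proper occurrence $p$ of $\beta$ there is a proper occurrence $q$ of $\beta'$ with $c_q\in M_{c_p}$ whose label is at least that of $p$.
\end{itemize}
Then $\beta\leq\beta'$.
\end{proposition}

Fix such a model, and take $\pi$ from Lemma \ref{contraction}. As $\pi(z')=z$ and $\pi$ does not increase distances, we have
\begin{equation}\label{height}
h(\pi(x))\leq h(x)\leq h(b(x))\qquad\text{for all vertices }x\neq z'\text{ of }\Delta(\beta').
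\end{equation}
Below, $p$ and $p_i$ are occurrences of $\beta$, while $q$ and $q_i$ are occurrences of $\beta'$.

\begin{lemma}\label{gate}
Let $p$ be a proper occurrence of level $j$. Let $P$ be a path in $S$ that contains $g_p$ and whose other vertices are higher than $g_p$. Let $P'$ be the path in $S'$ between the bases of two vertices of $\pi^{-1}(P)$.
\begin{itemize}
\item[(i)] Every gate on $P'$ has level at least $j$.
\item[(ii)] If $g_q$ lies on $P'$ and has level $j$, then $\pi(g_q)=g_p$. Furthermore, each of the sets $\pi^{-1}(\In(p))$ and $\pi^{-1}(\Out(p))$ is included in $\In(q)$ or in $\Out(q)$.
\end{itemize}
\end{lemma}
\begin{proof}
The set $\pi^{-1}(P)$ is connected and avoids $z'$. By Lemma \ref{land}(ii), its image under $b$ includes $P'$. So for a gate $g_q$ on $P'$ there is an $x\in\pi^{-1}(P)$ with $b(x)=g_q$. Then (\ref{height}) gives
\[
N+2j\leq h(\pi(x))\leq h(x)\leq h(g_q),
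\]
which proves (i).

If $q$ has level $j$, equality holds throughout. Thus $\pi(x)=g_p$, and $x=g_q$ by Lemma \ref{land}(iii). Each rib of $g_q$ is mapped to a walk of length at most $h(g_p)$ from $g_p$ to $z$. By Lemma \ref{land}(iv) this walk is a rib of $g_p$. Consequently $\pi^{-1}(\In(p))$ and $\pi^{-1}(\Out(p))$ avoid $b^{-1}(g_q)\cup\{z'\}$. Both sets are connected, so each has its bases in one component of $S'-g_q$.
\end{proof}

\begin{definition}
Proper occurrences $p$ and $q$ are \emph{matched} if they have the same level, $\pi(g_q)=g_p$, and $\pi^{-1}(\In(p))\subseteq\In(q)$.
\end{definition}

The last inclusion also holds for the two roots, because $\pi(z')=z$.

A large mountain in $\Delta(\beta')$ could accommodate many small mountains of $\Delta(\beta)$ on its slopes. The counting argument in the next proof excludes this up to the first place where two sums differ.

\begin{lemma}\label{body}
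Let $p$ and $q$ be matched, or let them be the two roots. Assume $\eta(p)=\eta(q)$ and $\pi(c_q)=c_p$. Assume also that $\tilde p\leq\tilde q$ whenever $\tilde p$ is matched with a proper descendant $\tilde q$ of $q$. Then the body of $p$ is less than or equal to the body of $q$.
\end{lemma}
\begin{proof}
Write the bodies as $p_1+\dots+p_r$ and $t_1+\dots+t_s$, and suppose that the first is greater. Then there is an $n\leq r$ such that $t_i=p_i$ for $i<n$, and $t_i<p_n$ for $n\leq i\leq s$. Fix $i\leq n$. Let $j$ be the level of $p_i$, and put $d=N+2j+2$. The two bodies have the same summands of level greater than $j$.

\emph{Step 1: counting.} Let $W$ be the component of $c_p$ in $\{v\in S_p: h(v)\geq d\}$, and put
\[
U=\{x\in b^{-1}(W): h(x)\geq d\}.
\]
Define $W'$ and $U'$ from $q$ in the same way.

Consider the descendants of $p$ that are reached by a chain of children of level greater than $j$. The set $W$ consists of their gates, and of the vertices of height at least $d$ on their spines and on the spine of $p$. A gate of level at most $j$ has no neighbour of height at least $d$. So the tree $W$, its heights, and the numbers of higher and lower neighbours that its vertices have in $S$ are determined by three data: the number $\eta(p)$, the level of $p$ if $p$ is proper, and the summands of level greater than $j$. These data agree for $p$ and $q$. Lemma \ref{land}(iii) yields $|U|=|U'|$, and it also shows that $U$ is connected.

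The set $\pi^{-1}(U)$ is therefore connected. It contains $c_q$, is included in $\In(q)$, and has all heights at least $d$ by (\ref{height}). By Lemma \ref{land}(ii) it is included in $U'$. Since $\pi$ is surjective and $|U|=|U'|$, we obtain
\[
\pi^{-1}(U)=U'.
\]

\emph{Step 2: finding a match for $p_i$.} Choose $x\in\pi^{-1}(c_{p_i})$. Then $x\in\In(q)$ and $h(x)\geq d$. As $c_{p_i}\notin U$, Step 1 gives $x\notin U'$, so $b(x)\notin W'$. Hence the path $P'$ in $S'_q$ from $c_q$ to $b(x)$ drops below height $d$, although its ends do not. A lowest vertex of $P'$ has two higher neighbours, so it is a gate, and its level is at most $j$.

Apply Lemma \ref{gate} to $p_i$ and the path from $c_p$ to $c_{p_i}$. It shows that all gates on $P'$ have level at least $j$. Let $g_{q_i}$ be the first gate of level $j$ on $P'$. Then $q_i$ is a proper descendant of $q$, and we have $x\in\In(q_i)$ and $c_q\in\Out(q_i)$. By Lemma \ref{gate}(ii) we get $\pi(g_{q_i})=g_{p_i}$ and
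\begin{equation}\label{sides}
\pi^{-1}(\In(p_i))\subseteq\In(q_i),\qquad\pi^{-1}(\Out(p_i))\subseteq\Out(q_i).
\end{equation}
Thus $p_i$ and $q_i$ are matched, and $p_i\leq q_i$ by assumption.

Let $q_i^+$ be the child of $q$ that contains $q_i$. Its gate is the first gate on $P'$. So if $q_i^+$ has level at most $j$, then $q_i^+$ and $q_i$ are the same occurrence.

\emph{Step 3: comparing the sums.} We now have $q_i$ for all $i\leq n$. For $l\neq i$ we have $\In(p_i)\subseteq\Out(p_l)$, so (\ref{sides}) shows that $\In(q_i)$ meets $\Out(q_l)$. Hence the occurrence $q_i$ is neither $q_l$ nor a descendant of $q_l$.

We prove by induction on $i\leq n$ that $i\leq s$, that $q_i$ is a child of $q$, and that $p_i$, $q_i$, $t_i$ are equal as terms. By the induction hypothesis, $q_1,\ldots,q_{i-1}$ are distinct children of $q$ with the terms $t_1,\ldots,t_{i-1}$. The child $q_i^+$ is none of them. So $i\leq s$ and $q_i^+\leq t_i\leq p_i$. In particular, the level of $q_i^+$ is at most that of $p_i$, whence $q_i^+$ is $q_i$. Now $p_i\leq q_i\leq t_i\leq p_i$, which completes the induction.

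For $i=n$ this contradicts the choice of $n$.
\end{proof}

\begin{lemma}\label{matched}
If $p$ and $q$ are matched, then $p\leq q$.
\end{lemma}
\begin{proof}
We use induction on the length of $q$. Let $k$ be the common level, and let $x$ be the label of $p$. By (b) there is an occurrence $q^*$ with $\pi(c_{q^*})=c_p$ whose label is at least $x$. From (\ref{height}) we get $\eta(q^*)\geq\eta(p)$. As $c_{q^*}\in\In(q)$, there is a chain of children $q=q_0,q_1,\ldots,q_m=q^*$. Write $x_i$ for the label of $q_i$. The gates $g_{q_i}$ lie on the path from $g_q$ to $c_{q^*}$. Lemma \ref{gate}, applied to the path from $g_p$ to $c_p$, shows that every $q_i$ has level at least $k$.

\emph{Case 1:} Some $q_i$ with $i\geq1$ has level $k$. Since $c_{q^*}\in\In(q_i)$, Lemma \ref{gate}(ii) shows that $p$ and $q_i$ are matched. The induction hypothesis gives $p\leq q_i$, and (\ref{nf}) gives $q_i<q$.

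\emph{Case 2:} $m\geq1$, and $q_1,\ldots,q_m$ have levels greater than $k$. By Lemma \ref{rank}(ii),
\[
(x,\eta(p))\leq(x_m,\eta(q_m))<(x_0,\eta(q)).
\]
So $p<q$ by Lemma \ref{rank}(i).

\emph{Case 3:} $m=0$. Then $x\leq x_0$ and $\eta(p)\leq\eta(q)$. If one of these inequalities is strict, Lemma \ref{rank}(i) gives $p<q$. Otherwise $p$ and $q$ have the same level and label, and Lemma \ref{body} applies by the induction hypothesis.
\end{proof}

\begin{proof}[Proof of Proposition \ref{planar}]
From $\pi(o')=o$ and (\ref{height}) we get $\lev(\beta)\leq\lev(\beta')$. If this is strict, then $\beta<\beta'$. Otherwise Lemma \ref{body} applies to the roots, in view of Lemma \ref{matched}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
Extend the well-ordering $\fX$ by a new least element $\bot$ and two new elements $\top_1<\top_2$ at the top. Take $N=2$. In $\Delta(\beta)$, give $z$ the label $\top_2$ and $o$ the label $\top_1$. Give each other peak $c_p$ the label of $p$, and all remaining vertices the label $\bot$. A labelled model of $\Delta(\beta)$ in $\Delta(\beta')$ must have $z'\in M_z$, hence $o'\in M_o$, and hence it satisfies (b). By Proposition \ref{planar}, a descending sequence in $\OTX$ would yield a counterexample to $\LPM$.
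\end{proof}

\section{Proof of the Main Theorem: Removing the labels}\label{s5}
Fix $\nu\geq1$. The levels $k\geq\nu$ of a notation in $\OT$ will be represented within landscapes. The finitely many levels below $\nu$ will be represented by the way in which landscapes are glued together.

\subsection{Notations as labels}
Call a term of $\OT$ \emph{bounded} if each of its subterms $D_\omega c$ satisfies $c<D_\nu0$. From now on, $\fX$ is the set of bounded terms of the form $D_\omega c_1+\dots+D_\omega c_r$ with $r\geq0$, ordered as in $\OT$. If $c<D_\nu0$ is bounded, then $G_\omega(c)=\emptyset$, and so $D_\omega c\in\fX$.

\begin{definition}
A bounded term can be written uniquely as $a=A+p_1+\dots+p_r$, where $A\in\fX$ and each $p_i$ has the form $D_kc$ with $k<\omega$. Define recursively
\[
a^\flat=(A,\;p_1^\circ+\dots+p_r^\circ),\qquad
(D_kc)^\circ=\begin{cases}\sD_k(c^\flat)&\text{if }k\geq\nu,\\ \sD_0(D_\omega D_kc,\,0)&\text{if }k<\nu.\end{cases}
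\]
Each $A\in\fX$ has exactly one of the three forms below, where $j<\nu$. We define a number $\lambda(A)<\nu$ and an $\fX$-term $\sigma(A)$ by
\[
\begin{array}{l|c|l}
A&\lambda(A)&\sigma(A)\\ \hline
0&0&0\\
D_\omega0+A'&0&\sD_0(A',0)\\
D_\omega(D_ja+c)+A'&j&\sD_2(a^\flat)+\sD_1(D_\omega c,0)+\sD_0(A',0).
\end{array}
\]
\end{definition}

The properties in the next lemma are modelled on the $\nu$-collapses of Freund and Rathjen \cite{FR}.

\begin{lemma}\label{collapse}
\begin{itemize}
\item[(i)] $\sigma(A)\in\OTX$, and each label in $\sigma(A)$ contains fewer symbols $D_v$ than $A$.
\item[(ii)] $A<B$ holds if and only if $(\lambda(A),\sigma(A))<(\lambda(B),\sigma(B))$ lexicographically.
\item[(iii)] Suppose that, for all $i<m$, $A_{i+1}$ is a label in $\sigma(A_i)$ and $\lambda(A_{i+1})\geq\lambda(A_0)$. Then $\sigma(A_m)\leq\sigma(A_0)$.
\end{itemize}
\end{lemma}
\begin{proof}
Bounded terms are compared first by their parts in $\fX$ and then by the remaining sums. Since $\nu\geq1$, an induction on length shows that $\flat$ and $\circ$ are strictly increasing. A second induction shows
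\[
E_k(\gamma)\subseteq\{e^\flat: e\in G_{\max(k,\nu)}(a)\}\qquad\text{for $a^\flat=(A,\gamma)$ and $k\geq1$}.
\]
Thus (\ref{nf}) holds for $(D_kc)^\circ$ when $k\geq\nu$. It also holds for $\sD_2(a^\flat)$ in the third line of the table, because $G_{\max(2,\nu)}(a)\subseteq G_j(a)$ and $D_ja\in\OT$. For terms with body $0$ it is vacuous. This gives $\sigma(A)\in\OTX$. A label in $a^\flat$ has at most one symbol more than $a$, which yields the rest of (i).

For (ii), note that $\lambda$ is weakly increasing. Terms from an earlier line of the table are smaller than terms from a later line, and the same holds for their images under $\sigma$. Within the second line both sides are ordered by $A'$. Within the third line, for fixed $j$, both are ordered lexicographically by $(a,c,A')$.

We prove (iii) by induction on $m$. Let $m\geq1$ and $j=\lambda(A_0)$, and write $A_0$ as in the table. If $A_1$ is $A'$ or $D_\omega c$, then $A_1<A_0$. By (ii) we get $\lambda(A_1)=j$ and $\sigma(A_1)<\sigma(A_0)$, and the induction hypothesis applies to $A_1,\ldots,A_m$.

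Otherwise $A_0=D_\omega(D_ja+c)+A'$, and $A_1$ is a label in $a^\flat$. Define $F$ by the clauses for $G_j$, except that $F(D_\omega e)=F(e)$. Then $F(e)\subseteq G_j(e)$. As $j<\nu$, an induction on $e$ shows that $F(B)\subseteq F(e)$ for every label $B$ in $e^\flat$. Moreover, if $B=D_\omega(D_le+e')+B'$ with $j\leq l<\nu$, then
\[
F(B)=\{e\}\cup F(e)\cup F(e')\cup F(B').
\]
Together with $F(D_\omega0+B')=F(B')$ this gives
\[
F(A_m)\subseteq\dots\subseteq F(A_1)\subseteq F(a)\subseteq G_j(a).
\]
If $A_m$ belongs to one of the first two lines of the table, then clearly $\sigma(A_m)<\sigma(A_0)$. If $A_m=D_\omega(D_le+e')+B'$, then $e\in G_j(a)$. So $e<a$, and again $\sigma(A_m)<\sigma(A_0)$.
\end{proof}

\subsection{Gluing landscapes}
We express $\lambda$ by the sizes of adhesion sets. The idea of enforcing a gap condition through the sizes of separations goes back to \cite{FRS}. All landscapes are now formed with $N=2\nu+5$.

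\begin{definition}
For $A\in\fX$ we define a finite rooted tree $\mathcal T(A)$. Each node $u$ carries its own copy $\Delta_u$ of a landscape, with distinguished vertices $z_u$ and $o_u$. The top node $u$ has the \emph{value} $A_u=A$ and the landscape $\Delta(\sigma(A))$. It has the following children.
\begin{enumerate}
\item For each proper occurrence $p$ of $\sigma(A)$, with label $B$ say, there is a child that is the top node of a copy of $\mathcal T(B)$. It is \emph{attached} at $c_p$ and has \emph{width} $\lambda(B)$.
\item There is one further child, a \emph{marker}. It is attached at $z_u$ and has width $\nu$. It carries $\Delta(0)$ and has neither a value nor children.
\end{enumerate}
The recursion terminates by Lemma \ref{collapse}(i).

The unlabelled graph $\Gamma(A)$ is obtained as follows. For each node $u$, add to $\Delta_u$ the \emph{apices} $a_{u,0},\ldots,a_{u,\nu}$, which are adjacent to each other and to all of $\Delta_u$. Call the resulting graph $T_u$. If $v$ is a child of $u$ that is attached at $x$ and has width $l$, identify $o_v$ with $x$, and identify $a_{v,i}$ with $a_{u,i}$ for $i<l$. Finally add a clique $Q$ with $\nu+6$ vertices, which shares with the rest only the vertex $o_u$ of the top node.
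\end{definition}

The graphs $T_u$ and $Q$ are the bags of a tree-decomposition of $\Gamma(A)$, with $Q$ placed above the top node. Give the top node width $0$. Then the adhesion set above a node $v$ of width $l$ is the clique
\[
J_v=\{o_v\}\cup\{a_{v,i}:i<l\},
\]
which has $l+1\leq\nu+1$ vertices. The children of $u$ are attached at distinct vertices, all different from $o_u$. The apex $a_{u,\nu}$ lies in no bag other than $T_u$.

Every bag is $(\nu+2)$-connected. No $T_u$ has a $K_{\nu+6}$ minor, since deleting its $\nu+1$ apices leaves a planar graph. By Lemma \ref{bag}, $\Gamma(A)$ has no $K_{\nu+7}$ minor.

\begin{proposition}\label{glue}
If $\lambda(A)=\lambda(B)=0$ and $\Gamma(A)\preceq\Gamma(B)$, then $A\leq B$.
\end{proposition}
\begin{proof}
Let $(M_x)$ be a model of $\Gamma(A)$ in $\Gamma(B)$, and write $Q'$ for the added clique of $\Gamma(B)$.

\emph{Step 1: bags go to bags.} By Lemma \ref{bag}, the model of each bag of $\Gamma(A)$ restricts to a model in some bag of $\Gamma(B)$. For $Q$ this bag must be $Q'$. So the sets $M_x$ with $x\in Q$ cover $Q'$. Hence the bag obtained for $T_u$ is $T_{f(u)}$ for some node $f(u)$ of $\mathcal T(B)$.

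We claim that $M_a$ contains an apex of $f(u)$ for each apex $a$ of $u$. By Lemma \ref{land}(v), $\Delta_u$ has $\nu+2$ disjoint subgraphs with a $K_4$ minor. In one of them, no vertex $x$ has an apex of $f(u)$ in $M_x$. If the claim failed for $a$, this subgraph and $a$ would produce a $K_5$ minor in the planar graph $\Delta_{f(u)}$.

Both nodes have $\nu+1$ apices. It follows that $M_x$ contains an apex of $f(u)$ exactly when $x$ is an apex of $u$. So the sets $M_x\cap\Delta_{f(u)}$ for $x\in\Delta_u$ form a model of $\Delta_u$ in $\Delta_{f(u)}$. Also $f$ is injective, because different nodes have different sets of apices.

\emph{Step 2: children go below children.} We show the following, proceeding downwards in $\mathcal T(A)$.
\begin{itemize}
\item[(1)] $o_{f(u)}\in M_{o_u}$.
\item[(2)] Let $v$ be a child of $u$, attached at $x$ and of width $l$. Then $f(u)$ has a child $v'$, attached at a vertex of $M_x$, such that $f(v)$ is $v'$ or a descendant of $v'$. All nodes on the path from $v'$ to $f(v)$ have width at least $l$.
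\end{itemize}
For the top node $u$, the set $M_{o_u}$ meets $Q'$ and $T_{f(u)}$, and hence it meets $J_{f(u)}$. As it contains no apex of $f(u)$, we get (1).

Now assume (1) for $u$, and let $v$ be as in (2). The $l+1$ sets $M_y$ with $y\in J_v$ meet both $T_{f(u)}$ and $T_{f(v)}$. So they meet all adhesion sets on the path between these two distinct bags, and each of these adhesion sets has at least $l+1$ vertices. The first of them has just one vertex $x'$ that is not an apex of $f(u)$. Therefore $x'\in M_x$. Since $x\neq o_u$, (1) gives $x'\neq o_{f(u)}$. Thus the path starts towards a child $v'$ of $f(u)$, which is attached at $x'$, and it continues downwards. This proves (2). The last adhesion set on the path is $J_{f(v)}$. It meets $M_x=M_{o_v}$, which contains no apex of $f(v)$. This proves (1) for $v$.

Suppose that $u$ is not a marker, and apply (2) to its marker child. Only markers have width $\nu$. Hence $f(u)$ has a marker child, so it is not a marker itself, and
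\begin{equation}\label{zz}
z_{f(u)}\in M_{z_u}.
\end{equation}

\emph{Step 3: comparing values.} For all nodes $u$ that are not markers we prove
\begin{equation}\label{values}
\sigma(A_u)\leq\sigma(A_{f(u)}),
\end{equation}
proceeding upwards in $\mathcal T(A)$. We apply Proposition \ref{planar} to the model of $\Delta_u$ in $\Delta_{f(u)}$ from Step 1. Its assumption (a) holds by (1) and (\ref{zz}).

To verify (b), let $p$ be a proper occurrence of $\sigma(A_u)$, and let $v$ be the child attached at $c_p$. The label of $p$ is $A_v$. Take $v'$ from (2). By (\ref{zz}) it is not attached at $z_{f(u)}$. So it is attached at a peak $c_q\in M_{c_p}$, where $q$ has the label $A_{v'}$. We need $A_v\leq A_{v'}$.

By (2) we have $\lambda(A_v)\leq\lambda(A_{v'})$. If this is strict, Lemma \ref{collapse}(ii) gives $A_v<A_{v'}$. Otherwise, again by (2), Lemma \ref{collapse}(iii) applies to the values along the path from $v'$ to $f(v)$. With (\ref{values}) for $v$ we obtain
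\[
\sigma(A_v)\leq\sigma(A_{f(v)})\leq\sigma(A_{v'}),
\]
and $A_v\leq A_{v'}$ follows from Lemma \ref{collapse}(ii). This establishes (\ref{values}).

Finally let $u$ be the top node. Since $\lambda(B)=0$, Lemma \ref{collapse}(iii) applies to the path from the top of $\mathcal T(B)$ to $f(u)$. Hence $\sigma(A)\leq\sigma(A_{f(u)})\leq\sigma(B)$, and $A\leq B$ by Lemma \ref{collapse}(ii).
\end{proof}

\subsection{From descending sequences to graphs}
\begin{proof}[Proof of Theorem \ref{main}(ii) and (iii)]
Let $c\in\OT$ be below $D_0D_\omega D_\nu0$. Its summands have the form $D_0a$ with $a<D_\omega D_\nu0$. Any subterm $D_\omega e$ of such an $a$ is a summand of $a$ or of an element of $G_0(a)$. Thus $D_\omega e\leq a$, and so $e<D_\nu0$. This shows that $c$ is bounded. Hence $D_\omega c\in\fX$, and $\lambda(D_\omega c)=0$.

Suppose that $c_0>c_1>\dots$ is a descending sequence of such terms. The graphs $H_i=\Gamma(D_\omega c_i)$ have no $K_{\nu+7}$ minor. By Proposition \ref{glue} there are no $i<j$ with $H_i\preceq H_j$. This contradicts $\GMT_{\nu+7}$ and proves (ii).

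For (iii), note that every term below $D_\omega0$ is below $D_\nu0$ for some finite $\nu\geq1$. Consequently every term below $D_0D_\omega D_\omega0$ is below some $D_0D_\omega D_\nu0$. Apply this to the first member of a descending sequence, and use (ii).
\end{proof}

We still have to see that these arguments are available in $\RCA$. The ordering $\OTX$ is primitive recursive in $\fX$, and the maps $\Delta$, $\sigma$ and $\Gamma$ are primitive recursive, uniformly in $N$ and $\nu$. Drawings on the sphere can be given by rotation systems. We used only that planarity is preserved under minors, and that a planar graph with $n\geq3$ vertices has at most $3n-6$ edges, with equality for triangulations. Both facts have elementary proofs.

Propositions \ref{planar} and \ref{glue} concern a fixed model of one finite graph in another. Every induction in their proofs is on a statement that is decidable relative to $\fX$. No well-foundedness assumption enters them. The only infinite object that we construct is a sequence of graphs computed from a given descending sequence, and it exists by recursive comprehension. This completes the proof of the Main Theorem.

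\begin{remark}\label{last}
A gap remains between Theorem \ref{main} and the upper bound in Theorem \ref{kr}. Our construction stops at $\Oo^2$ because each further level in the coefficient of $\Oo$ costs an apex, whereas the first graph of a counterexample to $\GMT$ excludes a fixed clique minor from all later ones. We conjecture that $\GMT$ is equivalent to $\WO(\psi_0(\Oo^2))$ over $\ACA$. We have proved one direction only. The other would seem to require a finer analysis of the proof of Robertson and Seymour.
\end{remark}

\begin{thebibliography}{99}
\bibitem{Bu} W. Buchholz: \emph{A new system of proof-theoretic ordinal functions}. Annals of Pure and Applied Logic 32 (1986) 195--207.

\bibitem{BFPS} W. Buchholz, S. Feferman, W. Pohlers, W. Sieg: \emph{Iterated Inductive Definitions and Subsystems of Analysis}. Lecture Notes in Mathematics 897 (Springer, 1981).

\bibitem{FKM} A. Freund, K. W. Kowalik, D. Manca: \emph{Fra\"iss\'e's conjecture, partial impredicativity and well-ordering principles, part II}. arXiv:2609.12581 (2026).

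\bibitem{FR} A. Freund, M. Rathjen: \emph{Well ordering principles for iterated $\Pi^1_1$-comprehension}. Selecta Mathematica 29 (2023), article 76.

\bibitem{FRS} H. Friedman, N. Robertson, P. Seymour: \emph{The metamathematics of the graph minor theorem}. In: Logic and Combinatorics, Contemporary Mathematics 65 (AMS, 1987) 229--261.

\bibitem{KR} M. Krombholz, M. Rathjen: \emph{Upper bounds on the graph minor theorem}. In: P. Schuster, M. Seisenberger, A. Weiermann (eds.), Well-Quasi Orders in Computation, Logic, Language and Reasoning (Springer, 2020).

\bibitem{Po} W. Pohlers: \emph{Subsystems of set theory and second order number theory}. In: S. Buss (ed.), Handbook of Proof Theory (Elsevier, 1998) 209--335.

\bibitem{RV} M. Rathjen, P. F. Valencia Vizca\'ino: \emph{Well ordering principles and bar induction}. In: R. Kahle, M. Rathjen (eds.), Gentzen's Centenary (Springer, 2015). arXiv:1405.4485.

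\bibitem{GM20} N. Robertson, P. Seymour: \emph{Graph minors XX. Wagner's conjecture}. Journal of Combinatorial Theory, Series B 92 (2004) 325--357.

\bibitem{GM23} N. Robertson, P. Seymour: \emph{Graph minors XXIII. Nash-Williams' immersion conjecture}. Journal of Combinatorial Theory, Series B 100 (2010) 181--205.

\bibitem{Si85} S. G. Simpson: \emph{Nonprovability of certain combinatorial properties of finite trees}. In: Harvey Friedman's Research on the Foundations of Mathematics (North-Holland, 1985) 87--117.

\bibitem{SOSA} S. G. Simpson: \emph{Subsystems of Second Order Arithmetic}, second edition (Cambridge University Press, 2009).

\bibitem{TR} I. A. Thomson, M. Rathjen: \emph{Well-ordering principles, $\omega$-models and $\Pi^1_1$-comprehension}. In: R. Kahle, M. Rathjen (eds.), The Legacy of Kurt Sch\"utte (Springer, 2020).
\end{thebibliography}

\end{document}
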